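# UNIPOTENT REPRESENTATIONS: CHANGING $q$ TO $-q$ IN EACH COHOMOLOGICAL DEGREE

Claude

*Autonomous unpublished manuscript*

ABSTRACT. When the longest element $w_0$ of the Weyl group is central, Deligne and Lusztig have defined an involution of the set of unipotent representations which matches the Euler characteristics of the varieties $X_w$ and $X_{ww_0}$. We show that, for all but finitely many $q$, it matches the individual cohomology groups, weight by weight. We also remove the hypothesis on $w_0$. For every $q$ we prove their conjecture on the cohomology of $X_{w_0}$, after correcting a sign convention in type $E_7$.

## INTRODUCTION

**0.1.** Let $G$ be a connected reductive group over an algebraic closure of $F_q$, and let $F$ be the Frobenius map of an $F_q$-structure, split or not. We assume that the Weyl group $W$ is irreducible. We write $|w|$ for the length of $w$, $w_0$ for the longest element, and $\nu=|w_0|$.

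Let $\phi$ be the automorphism of the Dynkin diagram induced by $F$, and let $\iota=-w_0$. Let $F^!$ be the Frobenius map of an $F_q$-structure inducing $\phi\iota$. If $w_0=-1$ we take $F^!=F$.

Let $\mathcal B$ be the flag variety, $\mathcal O_w\subset\mathcal B\times\mathcal B$ the $G$-orbit indexed by $w$, and $X_w=\{B;(B,FB)\in\mathcal O_w\}$. We write $H^i$ for $l$-adic cohomology with compact support and $H^i_k$ for its part of weight $k$. We set $H^\bullet=\oplus_iH^i$ and $H^*=\sum_i(-1)^iH^i$.

Let $\mathcal U$ be the set of unipotent representations of $G^F$, and let $(\xi:M)$ denote the multiplicity of $\xi\in\mathcal U$ in $M$. Let $a_\xi$ and $A_\xi$ be the valuation and the degree of the degree polynomial of $\xi$. We set
$$d_\xi=2\nu-A_\xi,\qquad m_\xi=2\nu-a_\xi-A_\xi .$$
The symbols $\mathcal U^!$ and $X^!_w$ refer to $F^!$.

**0.2.** We say that $\xi^!\in\mathcal U^!$ is a *transform* of $\xi\in\mathcal U$ if
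$$(\xi^!:H^*(X^!_{w_0w}))=(-1)^{A_\xi}(\xi:H^*(X_w))\quad\text{for all }w\in W.$$
The main theorem of Deligne and Lusztig [DL25, 0.4] says that, if $F$ is split and $w_0=-1$, their explicit involution sends each $\xi$ to a transform of $\xi$. Transforms exist in all cases (see [BMM93], or 4.4 below). Our main result removes the alternating sums.

**Theorem 0.3.** *There is a finite set $\Sigma$ of prime powers, depending only on the Dynkin diagram, with the following property. If $q\notin\Sigma$ and $\xi^!$ is a transform of $\xi\in\mathcal U$, then for all $w\in W$ and $i,k\in\mathbf Z$,*
$$(\xi^!:H^i_k(X^!_{w_0w}))=(\xi:H^{d_\xi-i}_{m_\xi-k}(X_w)).$$

We do not know whether $\Sigma$ can be taken to be empty. A sufficient condition for the formula to hold at a given $q$ is in 4.5.

**0.4.** A *word* is a sequence $\mathbf s=(s_1,\dots,s_n)$ of simple reflections, and $|\mathbf s|=n$. For each $w$ we fix a reduced word $\mathbf w$. Let $Z_{\mathbf s}$ be the variety of chains $(B_0,\dots,B_n)$ with $(B_{i-1},B_i)\in\bar{\mathcal O}_{s_i}$. Let $\bar X_{\mathbf s}\subset Z_{\mathbf s}$ be defined by $B_n=FB_0$.

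For two words $\mathbf s,\mathbf t$, let $X_{\mathbf s,\mathbf t}$ be the open subset of $\bar X_{\mathbf{st}}$ where $B_{i-1}\ne B_i$ for $i\le|\mathbf s|$. For empty $\mathbf t$ we write $X_{\mathbf s}$. Thus $X_{\mathbf w}=X_w$.

**Theorem 0.5.** *Fix words $\mathbf s,\mathbf t$. For $q$ outside a finite set, and for every $q$ if $\mathbf s$ is empty, the following holds for all $\xi$, all transforms $\xi^!$ of $\xi$, and all $i,k$:*
$$(\xi^!:H^i_k(X^!_{\mathbf w_0\mathbf s,\mathbf t}))=(\xi:H^{i-d_\xi}_{k-m_\xi}(X_{\mathbf s,\mathbf t})).$$

Summing over $i$ with signs in 0.3 gives [DL25, 4.3], except that the weight printed there is $k-m_\xi$ instead of $m_\xi-k$. The computation in [DL25, 4.2] replaces $T_{ww_0}=T_{w^{-1}}^{-1}T_{w_0}$ by $T_{w^{-1}}T_{w_0}$, so the printed formula belongs to the situation of 0.5. The trivial representation, with $w=w_0$, shows that the correction is needed.

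**0.6.** Let $\mathbf H$ be the Iwahori–Hecke algebra, with $(T_s+1)(T_s-v^2)=0$. Let $E(v)$ be the module attached to $E\in\mathrm{Irr}(W)$. Suppose now that $F$ is split. Then $H^0(X_1)=\oplus_EE(\sqrt q)\otimes\xi_E$ with $\xi_E\in\mathcal U$.

Define $t_w:X^!_{w_0}\to X^!_{w_0}$ by the conditions $(B,t_wB)\in\mathcal O_w$ and $(t_wB,F^!B)\in\mathcal O_{w^{-1}w_0}$. By [L78], the assignment $T_s\mapsto-t_s^*$ is an action of $\mathbf H$ with $v^2=-q$. Hence
$$H^i(X^!_{w_0})=\oplus_EE(\sqrt{-q})\otimes H^i(X^!_{w_0})_E .$$

If the family $c$ of $E$ has $|c|\ne2$, then $\xi_E$ has a unique transform $\xi_E^!$ (see 5.3). If $|c|=2$, so that $W$ is of type $E_7$ or $E_8$, we define $\xi_E^!$ as in [DL25, 2.4], using a choice of $\sqrt{-1}$. In that case we take $\sqrt{-q}=(-1)^\nu\sqrt{-1}\sqrt q$.

**Theorem 0.7.** *For every $q$ and every $E$, the module $H^i(X^!_{w_0})_E$ is $\xi_E^!$ if $i=d_{\xi_E}$, and is $0$ otherwise. It has weight $m_{\xi_E}$.*

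For $w_0=-1$ this is the strong form of the conjecture in [DL25, 5.4]. The factor $(-1)^\nu$ does not appear there. It matters only in type $E_7$, where it is necessary (see 5.4).

**0.8.** The closest earlier result on individual cohomology groups is the theorem of Bonnafé, Dudas and Rouquier [BDR20] on translation by the full twist $\mathbf w_0\mathbf w_0$. Theorem 0.5 extracts a square root of that translation. We use their theorem to compute the shift $d_\xi$.

The disjointness of the groups $H^i(X^!_{w_0})$, and the fact that the Hecke algebra gives all their endomorphisms, go back to [L78]. Eteve [Et26b] has recently proved results of this kind for other roots of the full twist. Theorem 0.7 determines which representation goes with which $E$, and in which degree.

Our method rests on the description of unipotent representations as a trace of Frobenius on the Hecke category. This is due to Eteve [Et24], Zhu [Z25] and Gaitsgory–Rozenblyum–Varshavsky [GRV26], following Lusztig [L15]. The idea of replacing $q$ by an indeterminate in this trace is Eteve's [Et26a]. Since we need weights, §§1–3 prove an elementary graded version of these results, using the quantum horizontal trace of [BPW19].

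The new step is in §4: the half twist turns a simple trace with parameter $q$ into a simple trace with parameter $-q$. Lemma 4.1 is known (see [EH24]), and Lemma 4.2 is an argument of the kind used in [Et26b]. Theorem 0.7 is proved in §5.

## 1. THE CATEGORY $\mathcal T$

**1.1.** We may assume that $G$ is adjoint. Let $V$ be the $\mathbf Q$-span of the roots, and let $R=S(V)$ with $V$ in degree $2$. For $y\in W$, let $R(y)$ be the bimodule $R$ with right action twisted by $y$.

We identify a word $\mathbf s$ with the graded bimodule $R\otimes_{R^{s_1}}R\otimes\dots\otimes_{R^{s_n}}R$, so that concatenation is $\otimes_R$. The empty word is $\mathbf 1$, and the reverse of $\mathbf s$ is $\bar{\mathbf s}$. Let $\mathcal S$ be the category of words, where $\mathrm{Hom}(\mathbf s,\mathbf t)$ is the graded space of all bimodule maps. Diagram automorphisms act on $\mathcal S$.

For a simple reflection $s$ with root $\alpha$ we have the morphisms

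- $\mu:s\to\mathbf 1$, $f\otimes g\mapsto fg$;
- $\gamma:\mathbf 1\to s$, $1\mapsto(\alpha\otimes1+1\otimes\alpha)/2$;
- $\eta_s:\mathbf 1\to ss$, the composite of $\gamma$ with $f\otimes g\mapsto f\otimes1\otimes g$;
- $\epsilon_s:ss\to\mathbf 1$, $f\otimes g\otimes h\mapsto fh(g-sg)/\alpha$.

Nesting the last two gives $\eta_{\mathbf x}:\mathbf 1\to\mathbf x\bar{\mathbf x}$ and $\epsilon_{\mathbf x}:\bar{\mathbf x}\mathbf x\to\mathbf 1$, of degrees $2|\mathbf x|$ and $-2|\mathbf x|$. They make $\bar{\mathbf x}$ a dual of $\mathbf x$. By [S07]:

(a) *every word $\mathbf x$ is a direct summand of a finite sum of shifts of the words $\mathbf w$ with $|w|\le|\mathbf x|$.*

**1.2.** Let $\langle n\rangle$ raise internal degrees by $n$. Let $\mathcal K$ be the homotopy category of bounded complexes of finite sums of even shifts of words. The notation $\mathrm{Hom}_{\mathcal K}$ includes all internal degrees. Set
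$$\Delta_s=(s\xrightarrow{\mu}\mathbf 1),\qquad\nabla_s=(\mathbf 1\langle2\rangle\xrightarrow{\gamma}s),$$
with $s$ in cohomological degree $0$. Define $\Delta_{\mathbf s},\nabla_{\mathbf s}$ by tensor product, and write $\Delta_w=\Delta_{\mathbf w}$, $\nabla_w=\nabla_{\mathbf w}$. We use three standard facts.

(a) The $\Delta_s$ satisfy the braid relations in $\mathcal K$, and $\Delta_s\nabla_s\cong\nabla_s\Delta_s\cong\mathbf 1\langle2\rangle$ [R06].

(b) $\mathrm{Hom}_{\mathcal K}(\Delta_y,\nabla_{y'}[j])$ is a shift of $R(y)$ if $y=y'$ and $j=0$, and is zero otherwise [LW14].

(c) On $\Delta_y$, left multiplication by $f\in V$ is homotopic to right multiplication by $y^{-1}f$. (For $y=s$ the homotopy is a multiple of $\gamma$.)

Put $b_{\mathbf s}=(1+s_1)\cdots(1+s_n)\in\mathbf Z[W]$. Let $(\,,)$ be the form on $\mathbf Z[W]$ with orthonormal basis $W$.

(d) *$\mathrm{Hom}_{\mathcal K}(\mathbf s\Delta_y,\nabla_{y'}\mathbf t[j])$ is zero for $j\neq0$. For $j=0$ it has a filtration with $(b_{\mathbf s}y,\,y'b_{\mathbf t})$ subquotients, each a shift of some $R(y'')$.*

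Indeed, $s\Delta_y$ is an extension of internal shifts of $\Delta_y$ and $\Delta_{sy}$. For $sy>y$ this follows from the triangle $\Delta_s\to s\to\mathbf 1$. For $sy<y$ it then follows from $s\Delta_s\cong s\langle2\rangle$. The same holds for $\nabla_ys$, and (d) follows from (b).

**1.3.** Let $N$ be the order of the group generated by $W$ and the diagram automorphisms; it is even. Let $\Lambda=\mathbf Q[z,z^{-1},(z^N-1)^{-1}]$.

Let $\mathcal T=\mathcal T_\phi$ be the graded $\Lambda$-linear category obtained from $\Lambda\otimes\mathcal S$ by adjoining morphisms $r_{\mathbf s,\mathbf x}:\mathbf s\,\phi(\mathbf x)\to\mathbf x\mathbf s$ of degree $0$, with the relations

(a) $r_{\mathbf t,\mathbf y}\circ(g\otimes\phi h)=z^{\deg(h)/2}(h\otimes g)\circ r_{\mathbf s,\mathbf x}$ for homogeneous $g:\mathbf s\to\mathbf t$ and $h:\mathbf x\to\mathbf y$;

(b) $r_{\mathbf s,\mathbf 1}=1$ and $r_{\mathbf s,\mathbf{xy}}=r_{\mathbf{ys},\mathbf x}\circ r_{\mathbf s\phi(\mathbf x),\mathbf y}$.

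A *trace* over a commutative $\Lambda$-algebra is a graded $\Lambda$-linear functor from $\mathcal T$ to graded free modules of finite rank over that algebra. We apply traces termwise to complexes. We write $S^k$ for the part of internal degree $k$ of a trace $S$.

**1.4.** Put $u_{\mathbf x}=r\circ(1\otimes\phi\eta_{\mathbf x}):\mathbf s\to\bar{\mathbf x}\mathbf s\phi(\mathbf x)$. The relations 1.3 and the duality identities give
$$u_{\mathbf x}g=(1\otimes g\otimes1)u_{\mathbf x},\qquad u_{\mathbf y}u_{\mathbf x}=u_{\mathbf{xy}},\qquad r_{\mathbf s,\mathbf x}=(1\otimes\phi\epsilon_{\bar{\mathbf x}})u_{\bar{\mathbf x}}.$$
So $\mathrm{Hom}_{\mathcal T}(\mathbf s,\mathbf t)$ is spanned by the composites $gu_{\mathbf x}$ with $g$ in $\mathcal S$. By duality, it is spanned by the elements
$$[\mathbf x,\beta]=(\epsilon_{\mathbf x}\otimes1)(1\otimes\beta)u_{\mathbf x},\qquad\beta\in\mathrm{Hom}(\mathbf s\phi(\mathbf x),\mathbf{xt}).$$
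Let $h:\mathbf x\to\mathbf y$ be homogeneous and let $\beta:\mathbf s\phi(\mathbf y)\to\mathbf{xt}$. Applying 1.3(a) to the dual of $h$ gives

(a) $[\mathbf x,\beta(1\otimes\phi h)]=z^{\deg(h)/2+|\mathbf x|-|\mathbf y|}\,[\mathbf y,(h\otimes1)\beta]$.

**1.5.** Let $\mathcal F_n\subset\mathrm{Hom}_{\mathcal T}(\mathbf s,\mathbf t)$ be the span of the $[\mathbf x,\beta]$ with $|\mathbf x|\le n$. By 1.1(a) and 1.4(a), $\mathcal F_\nu$ is the whole space, and $\mathcal F_n/\mathcal F_{n-1}$ is spanned by the $[\mathbf w,\beta]$ with $|w|=n$. Put
$$M_w(\mathbf s,\mathbf t)=\Lambda\otimes\mathrm{Hom}_{\mathcal K}(\mathbf s\Delta_{\phi w},\nabla_w\mathbf t).$$
This is the quotient of $\Lambda\otimes\mathrm{Hom}(\mathbf s\phi(\mathbf w),\mathbf{wt})$ by the maps which factor through the differential of $\Delta_{\phi\mathbf w}$ or of $\nabla_{\mathbf w}$. These differentials involve shorter words. So by 1.4(a), $\beta\mapsto[\mathbf w,\beta]$ induces a map $M_w\to\mathcal F_n/\mathcal F_{n-1}$.

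For $f\in V$ define an operator on $M_w$ by $D_f(\beta)=zf\beta-\beta\,\phi(w^{-1}f)$. Apply 1.4(a) with $h$ equal to left multiplication by $f$, and use 1.2(c). This shows that the map above kills the image of $D_f$.

On a subquotient $\Lambda\otimes R(y)$, the operator $D_f$ is multiplication by $(z-y\phi w^{-1})f$. The endomorphism $z-y\phi w^{-1}$ of $\Lambda\otimes V$ is invertible. Hence 1.2(d) gives:

(a) *the operators $D_f$ make $M_w$ a free $\Lambda\otimes S(V)$-module of rank $(b_{\mathbf s}\phi(w),wb_{\mathbf t})$.*

Let $N_w=M_w/\sum_fD_fM_w$. We obtain surjections, natural for morphisms of $\mathcal S$ in both $\mathbf s$ and $\mathbf t$:

(b) $\oplus_{|w|=n}N_w(\mathbf s,\mathbf t)\to\mathcal F_n/\mathcal F_{n-1}$.

In particular $\mathrm{Hom}_{\mathcal T}(\mathbf s,\mathbf t)$ is generated over $\Lambda$ by $n(\mathbf s,\mathbf t)$ elements, where
$$n(\mathbf s,\mathbf t)=\sum_w(b_{\mathbf s}\phi(w),wb_{\mathbf t}).$$

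## 2. COMPARISON WITH COHOMOLOGY

**2.1.** Fix an isomorphism $\mathbf Q_l(1)\cong\mathbf Q_l$. Let $L_{\mathbf s}$ be the direct image of $\mathbf Q_l$ under the map $Z_{\mathbf s}\to\mathcal B\times\mathcal B$ which takes a chain to its two ends.

We use Soergel's theorem in the form given in [BY13, §3]. It says that $H_G^\bullet(Z_{\mathbf s})$ is the bimodule $\mathbf Q_l\otimes\mathbf s$, and that
$$\mathrm{Hom}^\bullet_G(L_{\mathbf s},L_{\mathbf t})=\mathbf Q_l\otimes\mathrm{Hom}(\mathbf s,\mathbf t),$$
compatibly with convolution. The left side is also the equivariant Borel–Moore homology of $Z_{\mathbf s}\times_{\mathcal B\times\mathcal B}Z_{\mathbf t}$, see [CG97, 8.6].

Under this identification $\mu$ and $\gamma$ are the restriction and Gysin maps for $Z_{\mathbf 1}\subset Z_s$. The map $\eta_{\mathbf x}$ is pull-back to the variety of palindromic chains, followed by the Gysin map into $Z_{\mathbf x\bar{\mathbf x}}$. The map $\epsilon_s$ is the transpose of $\eta_s$.

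Restricting $L_{\mathbf s}$ to the graph of $F$ and taking cohomology defines a functor on $\mathcal S$:
$$\tau(\mathbf s)=H^\bullet(\bar X_{\mathbf s},\mathbf Q_l).$$
The map $G\times\mathcal B\to\mathcal B\times\mathcal B$, $(g,B)\mapsto g(B,FB)$, is smooth. It follows that $\bar X_{\mathbf s}$ is smooth and projective of dimension $|\mathbf s|$. It also follows that the morphism given by a closed $G$-stable subvariety of $Z_{\mathbf s}\times_{\mathcal B\times\mathcal B}Z_{\mathbf t}$ acts through the part of that subvariety lying over the graph.

**2.2.** For $a=|\mathbf x|$ and $n=|\mathbf s|$, consider the finite bijective morphism
$$\mathrm{rot}:\bar X_{\mathbf{xs}}\to\bar X_{\mathbf s\phi(\mathbf x)},\qquad(B_0,\dots,B_{a+n})\mapsto(B_a,\dots,B_{a+n},FB_1,\dots,FB_a).$$
Set $\tau(r_{\mathbf s,\mathbf x})=\mathrm{rot}^*$. Relation 1.3(b) is clear.

To check 1.3(a), let $\vartheta(B,B')=(B',FB)$, so that $\vartheta^2=F$. We have
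$$\tau(\mathbf{sy})=H^\bullet(\mathcal B\times\mathcal B,L_{\mathbf s}\otimes\vartheta^*L_{\mathbf y}),$$
naturally in both words. The map $\mathrm{rot}^*$ is $\vartheta^*$ followed by the isomorphism $F^*L_{\phi\mathbf x}\cong L_{\mathbf x}$. Now $F^*:H_G^{2j}(Z_{\phi\mathbf x})\to H_G^{2j}(Z_{\mathbf x})$ equals $q^j\phi^{-1}$. Hence $F^*(\phi h)=q^{\deg(h)/2}h$.

Thus $\tau$ is a trace over $\mathbf Q_l$, with $z\mapsto q$. It commutes with the action of $G^F$.

**Theorem 2.3.** *The $\Lambda$-module $\mathrm{Hom}_{\mathcal T}(\mathbf s,\mathbf t)$ is free of rank $n(\mathbf s,\mathbf t)$, and the maps 1.5(b) are bijective. For every $q$, the trace $\tau$ induces an isomorphism*
$$\mathbf Q_l\otimes_\Lambda\mathrm{Hom}_{\mathcal T}(\mathbf s,\mathbf t)\to\mathrm{Hom}_{G^F}(\tau(\mathbf s),\tau(\mathbf t)).$$

It is enough to show, for every $q$, that this map is onto and that its target has dimension $n(\mathbf s,\mathbf t)$. For then the coefficients of any relation among the generators found in 1.5 vanish at all prime powers, and so are zero. We prove these two statements in 2.4 and 2.5.

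**2.4.** The target is the $G^F$-invariant homology of $Y=\bar X_{\mathbf s}\times\bar X_{\mathbf t}$. To a pair of chains $(B_0,\dots,B_n)$, $(B'_0,\dots,B'_m)$, attach the sequence $p$ of relative positions of
$$(B_0,B'_0),\dots,(B_0,B'_m),(B_1,B'_m),\dots,(B_n,B'_m).$$
Each term of $p$ is either the preceding term or its product with the relevant simple reflection. On $Y$, if the first term is $w$ then the last is $\phi(w)$. There are $n(\mathbf s,\mathbf t)$ sequences with these properties.

Let $Y_p\subset Y$ and $Z_p\subset Z_{\mathbf s}\times Z_{\mathbf t}$ be the loci where the sequence is $p$. Order the sequences termwise by the Bruhat order. Then $Y_{\le p}=\cup_{p'\le p}Y_{p'}$ is closed.

Fix an $F$-stable Borel subgroup and an $F$-stable maximal torus $T$ in it. Write $\mathcal O_w=G/K$ and $\mathcal O_{\phi w}=G/F(K)$, where $K\supset T$ is connected and solvable.

Let $\mathbb A$ be the fibre, over the base point, of the map $Z_p\to\mathcal O_w$ given by $(B_0,B'_0)$. Choosing the Borel subgroups one at a time, we see that $\mathbb A$ is an iterated $\mathbf A^1$-bundle. Let $e$ be its dimension. The pair $(B_n,B'_m)$ defines a map $\pi:\mathbb A\to G/F(K)$. Put
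$$\hat{\mathbb A}=\{(a,h)\in\mathbb A\times G;\ \pi(a)=hF(K)\}.$$
The group $K$ acts on $\hat{\mathbb A}$ by $k(a,h)=(ka,khF(k)^{-1})$.

The variety $\{(g,a,h)\in G\times\hat{\mathbb A};\ g^{-1}F(g)=h\}$ is a $K$-torsor over $Y_p$, by $(g,a,h)\mapsto ga$. By Lang's theorem it is also a $G^F$-torsor over $\hat{\mathbb A}$. So $Y_p$ is smooth of pure dimension $e$, and the $G^F$-invariant part of its ordinary cohomology is $H_T^\bullet(\hat{\mathbb A})$.

There is a point $a_0\in\mathbb A$ all of whose Borel subgroups contain $T$. Then $\pi(a_0)=\dot yF(K)$ for some $\dot y$ normalizing $T$. The inclusion $\{a_0\}\times\dot yT\subset\hat{\mathbb A}$ is $T$-equivariant. It is an isomorphism on cohomology, since $\mathbb A$ and $F(K)/T$ are acyclic. The action of $T$ on $\dot yT$ is transitive with finite stabilizers. Hence $H_T^\bullet(\hat{\mathbb A})=\mathbf Q_l$.

So the invariant Borel–Moore homology of $Y_p$ is one-dimensional and lies in degree $2e$. All these degrees are even, so the long exact sequences of the stratification break into short ones. We obtain:

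(a) *the target in 2.3 has dimension $n(\mathbf s,\mathbf t)$. If for each $p$ we are given an invariant class on $Y_{\le p}$ with nonzero restriction to $Y_p$, then these classes form a basis of the target.*

**2.5.** Let $p$ begin with $w$, and put $\mathbf s'=\bar{\mathbf w}\mathbf s\phi(\mathbf w)$. A point of $Q=Z_{\mathbf s'}\times_{\mathcal B\times\mathcal B}Z_{\mathbf t}$ consists of two chains $(B_i)$, $(B'_j)$ as above, together with a chain of type $\mathbf w$ from $B_0$ to $B'_0$ and a chain of type $\phi(\mathbf w)$ from $B_n$ to $B'_m$.

Over $Z_p$ the two additional chains exist and are unique. So $Z_p$ embeds in $Q$. Its closure $Q'$ has dimension $\nu+|w|+e$, and it defines a morphism $g\in\mathbf Q_l\otimes\mathrm{Hom}(\mathbf s',\mathbf t)$. By 2.1, $\tau(g)$ is given by the part $Q'_F$ of $Q'$ lying over the graph of $F$. This has dimension $|w|+e$.

Let $J\subset\bar X_{\mathbf s'}$ be the locus where the chain of type $\phi(\mathbf w)$ is the image under $F$ of the chain of type $\mathbf w$. It is smooth of codimension $|w|$, and it maps to $\bar X_{\mathbf s}$. It is the inverse image under $\mathrm{rot}$ of the palindromic locus. Therefore $\tau(u_{\mathbf w})$ is given by a cycle with support $J$ and positive multiplicities.

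Consequently $\tau(gu_{\mathbf w})$ is the direct image in $Y$ of a refined intersection of $J$ and $Q'_F$. The support of this intersection maps into $Y_{\le p}$, and over $Y_p$ it maps bijectively onto $Y_p$. There it has the expected dimension $e$, so the intersection multiplicities are positive. By 2.4(a), the classes $\tau(gu_{\mathbf w})$ form a basis. This proves Theorem 2.3.

**2.6.** The complement of $X_{\mathbf s,\mathbf t}$ in $\bar X_{\mathbf{st}}$ is a divisor with normal crossings, by the smoothness noted in 2.1. Its closed strata are the $\bar X_{\mathbf s'\mathbf t}$, where $\mathbf s'$ runs over the proper subwords of $\mathbf s$.

The first page of the resulting spectral sequence is $\tau(\Delta_{\mathbf s}\mathbf t)$. By purity [D80], the spectral sequence degenerates at the second page. So, naturally in $\mathbf t$,

(a) $H^{j+k}_k(X_{\mathbf s,\mathbf t})=H^j(\tau^k(\Delta_{\mathbf s}\mathbf t))$.

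Poincaré duality on the closed strata gives:

(b) *the complex $\tau^k(\nabla_{\mathbf s})$ is dual to $\tau^{2|\mathbf s|-k}(\Delta_{\mathbf s})$.*

## 3. GENERIC TRACES

**3.1.** Let $\mathbf g=\oplus_w\mathbf w$ and $\mathcal A=\mathrm{End}_{\mathcal T}(\mathbf g)$. By 1.1(a), a trace $S$ is determined by the graded $\mathcal A$-module $S(\mathbf g)$. For $\xi\in\mathcal U$, let $\tau_\xi=\mathrm{Hom}_{G^F}(\xi,\bar{\mathbf Q}_l\otimes\tau)$. By 2.3, the specialization of $\mathcal A$ at $z=q$, over $\bar{\mathbf Q}_l$, is $\prod_\xi\mathrm{End}(\tau_\xi(\mathbf g))$.

Let $\mathfrak o=\bar{\mathbf Q}_l[[z-q]]$. By lifting idempotents of degree $0$, we see that $\tau_\xi$ lifts to a trace $S_\xi$ over $\mathfrak o$, unique up to isomorphism. By Nakayama's lemma, $\mathfrak o\otimes\mathcal A=\prod_\xi\mathrm{End}(S_\xi(\mathbf g))$.

Let $\mathbb K$ be an algebraic closure of $\mathbf Q(z)$. Let $\mathfrak S_\phi$ be the set of simple traces over $\mathbb K$, up to isomorphism and shift. We conclude that $\mathbb K\otimes\mathcal A$ is semisimple. Moreover, for each $(q,l)$, an embedding of $\mathbb K$ in an algebraic closure of the fraction field of $\mathfrak o$ gives a bijection $\mathcal U\to\mathfrak S_\phi$, $\xi\mapsto S_\xi$.

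**3.2.** For a trace $S$ over a field and a complex $C\in\mathcal K$, set
$$P_S(C)=\sum_{j,k}\dim H^j(S^k(C))\,x^{j+k}v^k.$$
Write $P_\xi=P_{\tau_\xi}$, and let $P_{S_\xi}$ refer to the generic fibre of $S_\xi$. By 2.6(a),
$$P_\xi(\Delta_{\mathbf s}\mathbf t)=\sum_{i,k}(\xi:H^i_k(X_{\mathbf s,\mathbf t}))\,x^iv^k .$$

(a) *We have $P_\xi(C)=P_{S_\xi}(C)$ if no $\tau_\xi^k(C)$ has nonzero cohomology in two consecutive degrees. The equality also holds for all $\xi$ when $q$ lies outside a finite set $\Sigma(C)$.*

Indeed, equality holds when the cohomology of $S_\xi(C)$ has no $\mathfrak o$-torsion. Torsion would contribute to two consecutive degrees of the special fibre, which proves the first assertion. For the second, $\mathrm{Hom}_{\mathcal T}(\mathbf g,C)$ is a bounded complex of free $\Lambda$-modules of finite rank. The torsion in its cohomology is supported at finitely many points. Over $\mathfrak o$, this complex contains a shift of each $S_\xi(C)$ as a direct summand.

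**3.3.** A complex $C$ has a class $[C]\in\mathbf H[v^{-1}]$, with $[\Delta_w]=T_w$. The known formula for Euler characteristics with weights ([L84, 3.8], [DMR07, §3.3]) says that

(a) $P_\xi(C)|_{x=-1}=\sum_E(\xi:R_E)\operatorname{tr}([C]\phi,E(v))$.

Here $E$ runs over the $\phi$-stable representations in the family of $\xi$, each with a chosen extension to $W\rtimes\langle\phi\rangle$, and $R_E$ is the corresponding almost character. The same formula holds for $P_{S_\xi}$.

The coefficients in (a) are constants, and the trace functions are linearly independent. Hence the grading on an element $S\in\mathfrak S_\phi$ obtained from 3.1 does not depend on $(q,l)$. We always use this grading.

The *type* of $\xi$ is the function $w\mapsto(\xi:H^*(X_w))$. It is the value of $P_{S_\xi}(\Delta_w)$ at $x=-1$, $v=1$, so each $S\in\mathfrak S_\phi$ has a type. The degree polynomial of $\xi$ is a linear function of its type [DL76, 7.9]. So $a_\xi$ and $A_\xi$ depend only on the type, and the negative of a type is never a type.

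We need one fact from the classification. See [L84, 4.23 and Appendix], [DM90, §6] and [GM20, §4.5].

(b) *If $q$ is not a square, the unipotent representations of a given type form one orbit under $\mathrm{Gal}(\bar{\mathbf Q}/\mathbf Q)$. Their character field is $\mathbf Q$, $\mathbf Q(\sqrt{\pm q})$, or the field of $n$-th roots of unity with $n=3,4,5$.*

The orbits with more than one element occur only for exceptional groups. They consist either of representations with non-real eigenvalue of Frobenius, or of the two $\xi_E$ with $E$ in a family $c$ such that $|c|=2$.

**Lemma 3.4.** *If $S,S_1\in\mathfrak S_\phi$ have the same type, then $P_S=P_{S_1}$.*

Take $q=2$. The field attached to this type in 3.3(b) is cyclic over $\mathbf Q$, so we can choose an odd prime $l$ inert in it. Write $S=S_\xi$ and $S_1=S_{\xi_1}$. Some element of $\mathrm{Gal}(\bar{\mathbf Q}_l/\mathbf Q_l)$ takes $\xi$ to $\xi_1$. Since $\tau$ is defined over $\mathbf Q_l$, it takes $\tau_\xi$ to $\tau_{\xi_1}$. Acting on $\mathfrak o$ coefficientwise, it takes $S_\xi$ to $S_{\xi_1}$, by uniqueness of lifts. The lemma follows.

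**3.5.** Let a bar denote the substitution $(x,v)\mapsto(x^{-1},v^{-1})$. A representation and its dual have the same type. So 2.6(b), 3.2(a) and 3.4 give, for $S\in\mathfrak S_\phi$,

(a) $P_S(\nabla_w)=(xv)^{2|w|}\,\overline{P_S(\Delta_w)}$.

## 4. PROOF OF THEOREMS 0.3 AND 0.5

Let $\Omega=\Delta_{w_0}$. It is invertible in $\mathcal K$. By 1.2(a) we have $\Delta_w\Omega\cong\Omega\Delta_{\iota w}$ and $\nabla_w\Omega\cong\Omega\nabla_{\iota w}$.

**Lemma 4.1.** *There are isomorphisms $\sigma_{\mathbf x}:\mathbf x\Omega\to\Omega\,\iota(\mathbf x)$ in $\mathcal K$, of degree $0$, such that for homogeneous $h:\mathbf x\to\mathbf y$,*
$$\sigma_{\mathbf y}(h\otimes1)=(-1)^{\deg(h)/2}(1\otimes\iota h)\sigma_{\mathbf x},\qquad\sigma_{\mathbf{xy}}=(\sigma_{\mathbf x}\otimes1)(1\otimes\sigma_{\mathbf y}).$$
*The same holds for $\Omega^{-1}$. The two families compose to the identity under $\Omega\Omega^{-1}\cong\mathbf 1$.*

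The space of degree $0$ morphisms $\mathbf 1[-1]\to\Delta_s$ is one-dimensional, and the cone of a nonzero one is $s$. Conjugation by $\Omega$ takes $\Delta_s$ to $\Delta_{\iota s}$, so it takes $s$ to $\iota s$. Thus $\mathbf x\Omega\cong\Omega\,\iota(\mathbf x)$ for every word $\mathbf x$.

As a complex of bimodules, $\Omega$ has cohomology only in degree $0$, where it is a shift of $R(w_0)$. Tensoring with $\Omega$ is an equivalence, and so is tensoring with $R(w_0)$. It follows that, on objects isomorphic to $\Omega\mathbf y$ for a word $\mathbf y$, the functor $H^0$ is fully faithful.

Let $\sigma_{\mathbf x}$ be the morphism whose $H^0$ is
$$\mathbf x\otimes R(w_0)\to R(w_0)\otimes\iota(\mathbf x),\qquad a\otimes1\mapsto1\otimes w_0(a).$$
Here $w_0$ acts on each tensor factor of $a$, so that $w_0(a)=(-1)^{\deg(a)/2}\iota(a)$. The required identities hold on $H^0$, hence in $\mathcal K$. The same construction applies to $\Omega^{-1}$, and the last assertion follows from $w_0^2=1$.

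**Lemma 4.2.** *Let $S$ be one of the $\tau_\xi$, or an element of $\mathfrak S_\phi$. There is an integer $n$ such that $H^j(S(\Omega\mathbf t))=0$ for all $j\ne n$ and all words $\mathbf t$.*

Let $C=\Omega\mathbf g$. By 2.3, the complex $\mathrm{Hom}_{\mathcal T}(C,C)$ has a filtration whose subquotients are sums of the complexes $N_w(C,C)$. These are obtained by applying $N_w$ termwise.

By 1.2(d), the cohomology of $M_w(C,C)$ in degree $j$ is the tensor product of $\Lambda$ with
$$\mathrm{Hom}_{\mathcal K}(\Omega\mathbf g\Delta_{\phi w},\nabla_w\Omega\mathbf g[j])\cong\mathrm{Hom}_{\mathcal K}(\mathbf g\Delta_{\phi w},\nabla_{\iota w}\mathbf g[j]).$$
This vanishes for $j\neq0$, again by 1.2(d).

By 1.5(a), $M_w(C,C)$ is a bounded complex of free $\Lambda\otimes S(V)$-modules. So $N_w(C,C)$ has no cohomology in positive degrees, even after a base change of $\Lambda$. The same is then true of $\mathrm{Hom}_{\mathcal T}(C,C)$.

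Over the field of $S$, the algebra $\mathcal A$ is split semisimple. Hence the cohomology of $\mathrm{Hom}_{\mathcal T}(C,C)$ contains $\mathrm{End}(H^\bullet(S(C)))$ as a direct summand. Therefore $H^\bullet(S(C))$ lies in a single degree, and the lemma follows from 1.1(a).

**4.3.** For $S$ and $n$ as in 4.2, set $S'(\mathbf t)=H^n(S(\Omega\mathbf t))$. Define $r'_{\mathbf s,\mathbf x}$ to be the map induced by
$$S(\Omega\mathbf s\,\phi\iota(\mathbf x))\xrightarrow{\ r\ }S(\iota(\mathbf x)\Omega\mathbf s)\xrightarrow{\ \sigma\otimes1\ }S(\Omega\mathbf x\mathbf s).$$
By 4.1, these maps satisfy the relations 1.3(a) and 1.3(b) with $(\phi,z)$ replaced by $(\phi\iota,-z)$. So *$S'$ is a trace for $\mathcal T_{\phi\iota}$ in which $z$ has been changed to $-z$.*

For $C\in\mathcal K$, the columns of the double complex $S(\Omega C)$ have cohomology only in degree $n$. Hence

(a) $H^{j+n}(S(\Omega C))\cong H^j(S'(C))$.

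This isomorphism is natural in $C$. It is compatible with $r'$, since $r$ and $\sigma\otimes1$ are represented by maps of double complexes.

Now let $S\in\mathfrak S_\phi$. Write $S'$ as a direct sum of simple traces $S'_i$. As above, each functor $\mathbf t\mapsto H^\bullet(S'_i(\Omega^{-1}\mathbf t))$ is a trace for $\mathcal T_\phi$. It is nonzero: otherwise $S'_i(\Omega^{-1}C)$ would be acyclic for all $C$, including $C=\Omega\mathbf g$. By (a) and the last assertion of 4.1, the direct sum of these traces is $S$.

So $S'$ is simple, and it determines $S$. Transporting $S'$ by an automorphism of $\mathbb K$ which sends $z$ to $-z$, we obtain a shift of an element $S^\natural\in\mathfrak S_{\phi\iota}$. The map $S\mapsto S^\natural$ is injective. It is bijective, since $\phi$ and $\phi\iota$ can be exchanged. By (a) there are integers $d(S)$, $m(S)$ such that

(b) $P_S(\Omega C)=x^{d(S)}v^{m(S)}P_{S^\natural}(C)$ for all $C\in\mathcal K$.

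**4.4.** We have $\Omega\cong\Delta_{w_0w}\Delta_{w^{-1}}$, so $\Omega\nabla_w\cong\Delta_{w_0w}\langle2|w|\rangle$. Together with 4.3(b) and 3.5(a) this gives

(a) $P_S(\Delta_{w_0w})=x^{d(S)}v^{m(S)}\,\overline{P_{S^\natural}(\Delta_w)}$.

Apply (a) twice:
$$P_S(\Delta_w)=x^{d(S)-d(S^\natural)}v^{m(S)-m(S^\natural)}P_{S^{\natural\natural}}(\Delta_w).$$
So $S$ and $S^{\natural\natural}$ have the same type up to sign, and hence the same type by 3.3. By 3.4 we get $P_{S^{\natural\natural}}=P_S$.

Choose $w$ at which the type of $S$ is nonzero. The last displayed formula shows that $d(S)=d(S^\natural)$ and $m(S)=m(S^\natural)$. Then 4.3(b) gives

(b) $P_S(\Omega^2\Delta_w)=x^{2d(S)}v^{2m(S)}P_S(\Delta_w)$.

Write $S=S_\xi$, with $q$ outside $\Sigma(\Delta_w)\cup\Sigma(\Omega^2\Delta_w)$. By [BDR20, Theorem B],
$$(\xi:H^i(X_{\mathbf w_0\mathbf w_0\mathbf w}))=(\xi:H^{i-2d_\xi}(X_w))\quad\text{for all }i.$$
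Setting $v=1$ in (b), we find $d(S)=d_\xi$.

For $E$ in the family of $\xi$, the element $T_{w_0}^2$ acts on $E(v)$ by $v^{2m_\xi}$ [L84, (5.12.2)]. Setting $x=-1$ in (b) and using 3.3(a), we find $m(S)=m_\xi$.

Finally put $x=-1$ and $v=1$ in (a). For any $q$ and any $\xi$, we see that:

(c) *the transforms of $\xi$ are exactly the elements of $\mathcal U^!$ which have the type of $S_\xi^\natural$.*

In particular transforms exist. Moreover $\xi$ is a transform of each of its transforms, and they have the same invariants $d$ and $m$.

**4.5.** Let $\xi^!$ be a transform of $\xi$, and let $S=S_{\xi^!}$. By 4.4(c) and 3.4 we have $P_{S^\natural}=P_{S_\xi}$.

Let $\Sigma$ be the union of the sets $\Sigma(\Delta_w)$, over all $w$ and all diagram automorphisms. For $q\notin\Sigma$, formula 4.4(a) becomes
$$P_{\xi^!}(\Delta_{w_0w})=x^{d_\xi}v^{m_\xi}\,\overline{P_\xi(\Delta_w)}.$$
This proves Theorem 0.3.

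By 3.2(a), this formula also holds at any $q$ for which neither $\xi$ in $H^\bullet(X_w)$ nor $\xi^!$ in $H^\bullet(X^!_{w_0w})$ occurs with the same weight in two consecutive degrees.

Theorem 0.5 follows in the same way from 4.3(b), with $C=\Delta_{\mathbf s}\mathbf t$. If $\mathbf s$ is empty, then $\tau_\xi(\mathbf t)$ has cohomology in a single degree, and so does $\tau_{\xi^!}(\Omega\mathbf t)$ by 4.2. So 3.2(a) applies for every $q$.

## 5. PROOF OF THEOREM 0.7

**5.1.** In this section $\phi=1$. Put $\theta_s=\epsilon_s\,r_{s,s}\,\eta_s\in\mathrm{End}_{\mathcal T_1}(\mathbf 1)$. We compute $\tau(\theta_s)$.

By an *$s$-line* we mean a fibre of the projection of $\mathcal B$ to the variety of parabolic subgroups of type $s$. The variety $\bar X_{ss}$ is the disjoint union of the $\ell\times\ell$, with coordinates $(B_0,B_1)$, where $\ell$ runs over the $F$-stable $s$-lines.

Let $B\in\ell^F$. The map $\eta_s$ sends the characteristic function of $B$ to the class of $\{B_0=B\}$. The map $\mathrm{rot}^*$ sends this to the class of $\{B_1=B\}$. The map $\epsilon_s$ sends this to the characteristic function of $\ell^F$. So $\tau(\theta_s)$ is the operator $T_s+1$ on $H^0(X_1)$.

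By 2.3, an identity in $\mathcal T_1$ holds if it holds after applying $\tau$ for every $q$. Hence the $\theta_s-1$ satisfy the relations of $\mathbf H$ with $v^2=z$, and $\theta_s\mu=(z+1)\mu$. Also $\theta_s$ factors through $\gamma$. So for any trace $S$ over a field:

(a) *$\theta_s-1$ acts on $S(\mathbf 1)$ by $z$ on the image of $S(\mu)$, and by $-1$ on the kernel of $S(\gamma)$.*

By uniqueness of lifts, the $\mathbf H$-module $S_\xi(\mathbf 1)$ is $E(v)$ for a suitable square root $v$ of $z$ if $\xi=\xi_E$. It is zero if $\xi$ is not one of the $\xi_E$.

**Lemma 5.2.** *Let $i:X^!_{w_0}\to X^!_{\mathbf w_0,s}$ be the closed embedding, and let $t=t_{\iota s}$. In $H^\bullet(X^!_{w_0})$, the image of $i^*$ is $\ker(t^*-q)$, and the kernel of the Gysin map $i_*$ is $\ker(t^*-1)$. These two subspaces are complementary.*

Let $\mathcal P$ be the variety of $\iota s$-lines $\ell$ such that the $s$-line $F^!\ell$ is opposite to $\ell$. For $B'\in F^!\ell$, let $\mathrm{pr}(B')$ be the unique point of $\ell$ not opposite to $B'$. The map $\mathrm{pr}:F^!\ell\to\ell$ is an isomorphism.

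The composite $\mathrm{pr}\circ F^!$ is an endomorphism of the tautological $\mathbf P^1$-bundle over $\mathcal P$. The variety $X^!_{w_0}$ is the complement of its fixed locus, and there the endomorphism equals $t$. Using $\mathrm{pr}$, we identify $X^!_{\mathbf w_0,s}$ with the variety of pairs of distinct points on a line $\ell\in\mathcal P$. Then $i(B)=(B,tB)$.

By Lang's theorem, the isomorphisms $\ell\cong\mathbf P^1$ which carry $\mathrm{pr}\circ F^!$ to the $q$-th power map form a $PGL_2(F_q)$-torsor over $\mathcal P$. After pulling back to this torsor, the fibrations and the maps $t$, $i$ become products. By the Künneth formula we are reduced to the case of
$$U=\mathbf P^1-\mathbf P^1(F_q),\qquad U'=\mathbf P^1\times\mathbf P^1-\text{diagonal},$$
with $t(a)=a^q$ and $i(a)=(a,a^q)$.

Here $t^*$ acts by $1$ on $H^1(U)$ and by $q$ on $H^2(U)$. The cohomology of $U'$ is one-dimensional in degrees $2$ and $4$, and zero otherwise. The space $H^2(U')$ is spanned by the difference of the two rulings. Its image under $i^*$ has degree $\pm(q-1)\ne0$. The map $i_*:H^2(U)\to H^4(U')$ is bijective, and $i_*$ kills $H^1(U)$. The lemma follows.

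**5.3.** Let $\rho\in\mathcal U^!$, and let $M_\rho=\mathrm{Hom}_{G^{F^!}}(\rho,H^\bullet(X^!_{w_0}))$. By 2.6(a) and 4.2 we have $M_\rho=\tau_\rho'(\mathbf 1)$. By 4.3, $\tau'_\rho$ is a trace for $\mathcal T_1$ with $z\mapsto-q$.

By the naturality in 2.6(a), the maps $\tau'_\rho(\mu)$ and $\tau'_\rho(\gamma)$ are $i^*$ and $i_*$. So 5.1(a) and 5.2 show that
$$\theta_s-1=-t_{\iota s}^*\quad\text{on }M_\rho .$$
The automorphism $T_s\mapsto T_{\iota s}$ of $\mathbf H$ is conjugation by $T_{w_0}$. Hence the module structure on $M_\rho$ given by the $\theta_s-1$ is isomorphic to the one in 0.6.

By 4.2, each complex $S_\rho(\Omega\mathbf t)$ has a special fibre with cohomology in a single degree $n$. Its own cohomology is therefore concentrated in degree $n$, is free over $\mathfrak o$, and commutes with base change. So the construction of 4.3 gives a trace $S'_\rho$ over $\mathfrak o$, with special fibre $\tau'_\rho$. Its generic fibre is a shift of $S_\rho^\natural$, with $z$ changed to $-z$.

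Now apply the last paragraph of 5.1 to $S_\rho^\natural$, and specialize the character of $S'_\rho(\mathbf 1)$ at $z=q$. Using 4.4(c), we obtain:

(a) *$M_\rho=0$ unless $\rho$ is a transform of some $\xi_E$. In that case $M_\rho\cong E(\pm\sqrt{-q})$ for some such $E$ and some sign.*

By Theorem 0.5 with $\mathbf s$ and $\mathbf t$ empty, $M_\rho$ then lies in degree $d_{\xi_E}$ and has weight $m_{\xi_E}$.

Suppose that the family $c$ of $E$ has $|c|\ne2$. By 3.3(b), $\xi_E$ is the only representation of its type. Since $S\mapsto S^\natural$ is a bijection compatible with types, $\xi_E$ has exactly one transform. Also, the character of $E(v)$ takes values in $\mathbf Z[v^2]$, so the sign in (a) is irrelevant. This proves Theorem 0.7 for such $E$.

**5.4.** Suppose that $|c|=2$. Then $F^!=F$, and $v\mapsto-v$ exchanges the two modules $E(v)$ with $E\in c$.

By [DL25, 2.4], the transforms of the $\xi_E$ are two representations whose eigenvalues of Frobenius are $\sqrt{-q}$ and $-\sqrt{-q}$, up to integral powers of $q$. For the special representation $E\in c$, the representation $\xi_E^!$ is by definition the one with eigenvalue $\sqrt{-1}\sqrt q$. By 5.3(a), each of these two transforms $\rho$ has $M_\rho\cong E(\sqrt{-q})$ for some $E\in c$. It remains to decide which.

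We have $t_{w_0}=F$, so $T_{w_0}$ acts on $M_\rho$ as $(-1)^\nu F^*$. On $E(v)$ it acts by $(-1)^{b_E}v^{m}$, where $m=m_{\xi_E}$ and $b_E$ is the lowest degree of a symmetric power of $V$ containing $E$ (see [DL25, 4.1]). Therefore
$$F^*=(-1)^{\nu+b_E}(\sqrt{-q})^{m}\quad\text{on }M_\rho .$$
The two members of $c$ have $b_E$ of opposite parity. For the special member the values are as follows.

| $W$ | $\nu$ | $b_E$ | $m$ | $F^*$ |
|---|---|---|---|---|
| $E_7$ | $63$ | $11$ | $63$ | $-\sqrt{-q}\,q^{31}$ |
| $E_8$ | $120$ | $11$ | $135$ | $\sqrt{-q}\,q^{67}$ |
| $E_8$ | $120$ | $26$ | $105$ | $\sqrt{-q}\,q^{52}$ |

In each case the eigenvalue is $(-1)^\nu\sqrt{-q}=\sqrt{-1}\sqrt q$ times a power of $q$. So the special $E$ goes with $\xi_E^!$, and the other member of $c$ goes with the other transform. This completes the proof of Theorem 0.7.

The first row of the table also shows that, in type $E_7$, the choice $\sqrt{-q}=\sqrt{-1}\sqrt q$ would exchange these two representations.
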